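\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Em}{\widetilde{\mathbb E}}
\newcommand{\Pm}{\widetilde{\mathbb P}}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{propA}{Proposition A}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Critical zeros of twisted $L$-functions of degree four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the twists of a fixed cusp form on $GL_4$ by primitive Dirichlet characters of conductor about $Q$. We show that a proportion at least $(\log\log Q)^{-3/2-\eps}$ of their zeros of bounded height lie on the critical line, and that almost every twist has $(\log Q)^{1-o(1)}$ such zeros. For the derivative of the completed $L$-function we obtain a positive proportion. The results are unconditional, and no mollified moment is used.
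\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $GL_4$ over $\mathbb Q$, of conductor $N_\pi$. We prove that its twists by Dirichlet characters
\[
L(s,\pi\otimes\chi)=\sum_{n\ge1}\lambda(n)\chi(n)n^{-s}
\]
have on average as many zeros on the line $\Re s=1/2$ as the Riemann Hypothesis predicts, apart from a power of the double logarithm of the conductor.

Let $\cF=\cF(Q)$ be the set of primitive characters $\chi \pmod q$ with $Q<q\le2Q$ and $(q,N_\pi)=1$. Fix $T>0$. The number $N(T,\chi)$ of zeros $\beta+i\gamma$ of $L(s,\pi\otimes\chi)$ with $0<\beta<1$ and $|\gamma|\le T$ satisfies
\begin{equation}\label{total}
N(T,\chi)\ll\log Q
\end{equation}
by \cite[Theorem 5.8]{IK}. Let $N_0(T,\chi)$ count the distinct zeros among these which have $\beta=1/2$ and odd order. We write $\cN(T,Q)$ and $\cN_0(T,Q)$ for the sums of these two numbers over $\chi\in\cF$.

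Conrey, Iwaniec and Soundararajan \cite{CIS} studied this problem in degrees one, two and three by Levinson's method and the asymptotic large sieve. In degree one their proportion $56\%$ was raised by Sono \cite{So}, and then by the pair correlation method of \cite{AF}. For Dirichlet $L$-functions there is now also a zero-free half-plane \cite{O}, and a proof of the Riemann Hypothesis has been announced \cite{Al}; we use neither. Conrey, Kwan, Lin and Turnage-Butterbaugh \cite{CKLT} recently worked out degrees two and three without the Ramanujan conjecture. They obtain the proportions $1/3$ and $1/9$, the latter unconditionally for self-dual forms.

These methods stop before degree four. The family has about $Q^2$ members, and the approximate functional equation already has length $Q^2$, so there is no room for a mollifier. In the analogous eighth moment of Dirichlet $L$-functions the known error term saves less than one logarithm \cite{CLMR}. The pair correlation method, with primes up to the power $\theta$ of the conductor, gives the proportion $2-1/\theta-\theta/3$, which is negative at our value $\theta=1/2$. Even the existence of one twist with $L(1/2,\pi\otimes\chi)\ne0$ is a recent theorem of Radziwi\l\l{} and Yang \cite{RY}. We know of no earlier lower bound for $\cN_0(T,Q)$.

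\begin{thm}\label{t1}
Let $T>0$ and $\eps>0$. If $Q$ is large in terms of $\pi$, $T$ and $\eps$, then
\[
\cN_0(T,Q)\ge\frac{\cN(T,Q)}{(\log\log Q)^{3/2+\eps}}.
\]
\end{thm}

A somewhat weaker bound holds for almost every individual twist.

\begin{thm}\label{t2}
Let $T>0$ and let $\omega(Q)\to\infty$. For all but $o(|\cF|)$ characters $\chi\in\cF$ we have
\[
N_0(T,\chi)\ge(\log Q)\exp\big(-\omega(Q)\sqrt{\log\log Q}\,\big).
\]
\end{thm}

The completed $L$-function is $\Lambda(s,\chi)=\gamma_\chi(s)L(s,\pi\otimes\chi)$, where
\[
\gamma_\chi(s)=(N_\pi q^4)^{s/2}\prod_{i=1}^4\Gamma_\R(s+\kappa_i)
\]
and the $\kappa_i$ depend only on $\pi$ and $\chi(-1)$. It is entire and satisfies
\begin{equation}\label{FE}
\Lambda(s,\chi)=\eps_\chi\overline{\Lambda(1-\bar s,\chi)},\qquad|\eps_\chi|=1.
\end{equation}
By Jensen's formula the zeros of $\Lambda'(s,\chi)$ also obey \eqref{total}. For these we get a positive proportion. The corresponding question for the zeta function was studied by Conrey \cite{C}.

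\begin{thm}\label{t3}
Let $T>0$ and $\eps>0$. There is $\kappa>0$ such that, for large $Q$ and all but at most $\eps|\cF|$ characters $\chi\in\cF$, the function $\Lambda'(s,\chi)$ has at least $\kappa\log Q$ distinct zeros $1/2+i\gamma$ with $|\gamma|\le T$.
\end{thm}

We assume neither self-duality nor the Ramanujan conjecture. The theorems apply, for example, to symmetric cubes and Rankin--Selberg products of holomorphic or Maass cusp forms, whenever the lift to $GL_4$ is cuspidal.

All three results come from a local statement. By \eqref{FE} the function
\[
\Xi(t)=\eps_\chi^{-1/2}\Lambda(\tfrac12+it,\chi)
\]
is real for real $t$. For $\nu=0,1$ let $p_\nu(t,H)$ be the proportion of $\chi\in\cF$ for which $\Xi^{(\nu)}$ takes both signs in
\[
[t-\delta,t+\delta],\qquad \delta=\frac{H\log H}{\log Q}.
\]

\begin{thm}\label{t4}
Put $\ell=\log\log Q$. Let $H_0\le H\le(\log Q)^{1/10}$, where $H_0$ is a large constant. The following hold as $Q\to\infty$, uniformly for $|t|\le T$.
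\begin{enumerate}
\item[(a)] If $H=\ell^{1+\eta}$ with fixed $0<\eta<1$, then $p_0(t,H)\gg\ell^{-1/2}(\log\ell)^{-1}$.
\item[(b)] If $\ell^{-1/2}\log H\to\infty$, then $p_0(t,H)\to1$.
\item[(c)] We have $p_1(t,H)=1-O((\log H)^{-1/2})$.
\end{enumerate}
\end{thm}

To deduce the first three theorems, let $m_\nu(\chi)$ be the measure of the set of $t\in[-T/2,T/2]$ within $\delta$ of a sign change of $\Xi^{(\nu)}$. For large $Q$ there are at least $m_\nu(\chi)/2\delta$ sign changes in $[-T,T]$. Integrating (a) over $t$, with $\eta<\eps$, and using \eqref{total}, we obtain Theorem \ref{t1}. Next, if $p_\nu(t,H)\ge1-\eps/2$ for all $|t|\le T$, then $m_\nu(\chi)\ge T/2$ for all but at most $\eps|\cF|$ characters. Hence (c), with $H$ a large constant, gives Theorem \ref{t3}. In Theorem \ref{t2} we may assume $\omega\le\ell^{1/4}$, and we apply (b) with $H=\exp(\frac12\omega\sqrt\ell)$.

We detect a sign change in the manner of Hardy, Littlewood and Selberg \cite{S}, by showing that $\int|\Xi|$ exceeds $|\int\Xi|$ on a short interval. In place of multiplying by a mollifier we \emph{divide} by an Euler product over the small primes. This leaves a sum over integers free of small primes whose length is still at most $Q^2$, so the classical large sieve applies.

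The integral of $\Xi$ comes from the terms with $n$ near $Q^2$. We split these according to the size of $\log(Q^2/n)$, and show that the $j$-th piece is typically at most about $e^{S_j}$, the size of an Euler product adapted to that piece. The integral of $|\Xi|$ is bounded below using only the first terms of the series, and the resulting mean value is about $H^{1/4}e^{S_0}$. So there is a zero unless some $S_j$ is much larger than $S_0$. The differences $S_0-S_j$ behave like a random walk with about $\ell$ steps, which stays positive with probability about $\ell^{-1/2}$. For $\Xi'$ the $j$-th piece has an extra factor $e^{-j}$, and no such restriction is needed.

\begin{remark}
Theorem \ref{t1} falls short of a positive proportion. Also our zeros are shown to have odd order, not to be simple, and the height $T$ is fixed. One factor $\ell$ in the loss comes from using Chebyshev's inequality on a rare event. The remaining factor $\ell^{1/2}$ appears to be present already when the values $\chi(p)$ and the root number in the approximate functional equation are replaced by independent random variables. For this heuristic reason we expect that a positive proportion requires information beyond the range of the large sieve.
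\end{remark}

\begin{remark}
Several of our tools are borrowed. Euler products at doubly exponential scales, and the associated random walk, are central in Harper's work on random multiplicative functions \cite{Ha}; see also Gerspach \cite{G} for sums weighted by $n^{-1/2}$. Comparison with the square of a short Dirichlet polynomial is standard for fractional moments \cite{HB}. In the Appendix, the truncation of Taylor series at a degree depending on the scale follows Radziwi\l\l{} and Soundararajan \cite{RS}, and the band-limited approximation of a barrier event follows Arguin, Bourgade and Radziwi\l\l{} \cite{ABR}.
\end{remark}

Throughout, $Q$ is large, and implied constants may depend on $\pi$, $T$, $\eps$ and $\eta$. An integer is called $y$-rough if all its prime factors exceed $y$.

\section{Estimates for the coefficients}

Let $\alpha_1(p),\dots,\alpha_4(p)$ be the local parameters of $\pi$, and put $\mu_p=\max_i|\alpha_i(p)|$. Then $|\lambda(p^k)|\le(k+1)^3\mu_p^k$. We use three known results.

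First, by \cite{LRS} and \cite{MS},
\begin{equation}\label{LRS}
\mu_p\le p^{1/2-1/17},\qquad\Re\kappa_i\ge-\tfrac12+\tfrac1{17}.
\end{equation}
Second, let $\pi'$ be a fixed unitary cuspidal representation of $GL_m$ over $\mathbb Q$. The Dirichlet coefficients of $-(L'/L)(s,\pi'\times\widetilde{\pi}')$ are non-negative, and their sum up to $x$ is $x+O(x(\log x)^{-3})$; see \cite{KT}. At an unramified prime power $p^k$ the coefficient is $|\sum_i\alpha_i'(p)^k|^2\log p$. Third, by Kim \cite{K}, there is an isobaric sum of unitary cuspidal representations whose $p$-th coefficient is $e_2(p)=\sum_{i<j}\alpha_i(p)\alpha_j(p)$ for all but finitely many $p$.

\begin{lemma}
For $x,y\ge2$ we have
\begin{gather}
\sum_{p\le x}\mu_p^2\log p\ll x,\qquad\sum_{p>y}\frac{\mu_p^4\log p}{p^2}\ll y^{-1/10},\label{mu}\\
\sum_{n\le x}|\lambda(n)|^2\ll x,\qquad\sum_{\substack{1<r\le x\\ r\ y\text{-rough}}}|\lambda(r)|^2\ll\frac{x}{\log y}.\label{rough}
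\end{gather}
If $y\le x$, $\Re s\ge0$ and $|s|\le1$, then
\begin{equation}\label{mertens}
\sum_{y<p\le x}\frac{|\lambda(p)|^2}{p^{1+s}}=\int_{\log y}^{\log x}e^{-s\xi}\frac{d\xi}{\xi}+O\big((\log y)^{-2}\big).
\end{equation}
\end{lemma}

\begin{proof}
For $p\nmid N_\pi$ the parameters are permuted by $\alpha\mapsto1/\bar\alpha$. Ordering them by decreasing modulus, we have $|\alpha_1|=\mu_p\ge1$ and $|\alpha_3|,|\alpha_4|\le1$. Therefore $\alpha_1^2=\alpha_1\lambda(p)-e_2(p)+O(\mu_p)$, and so
\[
\mu_p^2\ll1+|\lambda(p)|^2+|e_2(p)|^2.
\]
The second and third results above now give the first bound in \eqref{mu}. The other follows from $\mu_p^4p^{-2}\le\mu_p^2p^{-1-2/17}$.

If $p^k\le x$ then $\mu_p^{2k}\le\mu_p^2(x/p)^{15/17}$. So the higher prime powers, together with the finitely many ramified primes, contribute $O(x^{16/17}\log x)$ to the prime number theorem for $\pi\times\widetilde\pi$. Thus $\sum_{p\le x}|\lambda(p)|^2\log p=x+O(x(\log x)^{-3})$, and partial summation gives \eqref{mertens}.

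Finally, let $f\ge0$ be multiplicative, with $\sum_{p\le x}f(p)\log p\ll x$ and $\sum_p\sum_{k\ge2}f(p^k)p^{-k}\log p^k\ll1$. By \cite[Theorem III.3.5]{T},
\[
\sum_{n\le x}f(n)\ll\frac x{\log x}\sum_{n\le x}\frac{f(n)}n\ll\frac{x}{\log x}\exp\Big(\sum_{p\le x}\frac{f(p)}p\Big).
\]
By \eqref{mu} this applies to $|\lambda(n)|^2$ and, uniformly in $y$, to its restriction to the $y$-rough integers. With \eqref{mertens} it gives \eqref{rough}.
\end{proof}

\section{Averaging over the characters}

Put $X=Q^2$. We write $\E$, $\PP$ and $\|\cdot\|_m$ for the mean, the probability and the $L^m$ norm with respect to the uniform measure on $\cF$. Let $\varphi^*=\mathrm{id}*\mu*\mu$ count the primitive characters. Opening the convolution gives
\begin{equation}\label{phistar}
\sum_{\substack{q\le x\\(q,m)=1}}\varphi^*(q)=\frac{x^2}2\frac{\varphi(m)}m\prod_{p\nmid m}\Big(1-\frac1{p^2}\Big)^2+O(\tau(m)x\log^2x).
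\end{equation}
In particular $|\cF|\asymp X$, and the large sieve \cite[Theorem 7.13]{IK} reads
\begin{equation}\label{LS}
\Big\|\sum_{n\le x}c_n\chi(n)\Big\|_2^2\ll\Big(1+\frac xX\Big)\sum_{n\le x}|c_n|^2.
\end{equation}
Applying this to an $m$-th power, we obtain for positive integers $k,m$
\begin{equation}\label{moments}
\Big\|\sum_{p\le y}c_p\chi(p)^k\Big\|_{2m}\ll\sqrt m\,\Big(\sum_{p\le y}|c_p|^2\Big)^{1/2}\qquad\text{if }y^{km}\le X.
\end{equation}

For short sums we also use a random model. Put $\beta_p=(1-p^{-1})(1-p^{-2})^{-2}$ for $p\nmid N_\pi$, and $\beta_p=1$ otherwise. Then $2/3\le\beta_p\le1$ and $\beta_p=1+O(1/p)$. Let $\tilde\chi$ be completely multiplicative with independent values at the primes, where $\tilde\chi(p)$ is uniform on the unit circle with probability $\beta_p$ and is zero otherwise. The symbols $\Em$ and $\Pm$ denote expectation and probability after $\chi$ is replaced by $\tilde\chi$. We have
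\begin{equation}\label{model}
\E\,\chi(m)\bar\chi(n)=\Em\,\chi(m)\bar\chi(n)+O(Q^{-3/4})\qquad(m,n\le Q).
\end{equation}
For $m=n$ this follows from \eqref{phistar}. For $m\ne n$ the main term is zero, and the sum over the primitive characters modulo $q$ is at most $(q,m-n)$ in modulus.

\emph{From now on $B$ denotes a non-negative function on $\cF$ with $\|B\|_2\ll1$, which may change from one occurrence to the next.} By Minkowski's inequality, a sum or integral of such functions is another one, provided the weights are independent of $\chi$ and have bounded total mass.

\section{Approximating $\Xi$ by a Dirichlet polynomial}

Fix $t$ and $H$ as in Theorem \ref{t4}. Put
\[
\cL=\log X,\qquad D_j=e^{-j}\cL/H,\qquad y_j=e^{D_j}\qquad(0\le j\le J),
\]
where $J$ is the largest integer with $D_J\ge100$. Thus $J\asymp\ell$. We write $D=D_0$, $y=y_0$ and
\[
h=(\log H)/D=\delta/2.
\]
Further put
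\[
a(n)=\frac{\lambda(n)\chi(n)}{n^{1/2+it}},\qquad S_j=\Re\sum_{p\le y_j}a(p),\qquad Z(u)=\frac{\Xi(t+u)}{|\gamma_\chi(\frac12+it)|}.
\]
Note that $S_J=O(1)$.

Fix a smooth function $0\le\rho\le1$ with $\rho(x)=1$ for $x\le1$, $\rho(x)=0$ for $x\ge2$, and $|\rho^{(k)}|\le C^{k+1}k!^{3/2}$ for all $k$. On compact sets, derivative bounds of this type are preserved by differentiation, linear substitutions, products, and multiplication by analytic functions. A compactly supported function satisfying them has Fourier transform
\begin{equation}\label{gevrey}
\ll e^{-|v|^{1/2}}.
\end{equation}
Our approximation to $Z$ is built from the following sum, which is supported on $n\le X$:
\[
F(u)=\sum_na(n)\Big(\frac Xn\Big)^{iu}\Big(1-\rho\Big(\frac{\log(X/n)}{D_J}\Big)\Big).
\]

\begin{lemma}\label{afe}
There is $\vartheta=\vartheta_\chi$ of modulus one such that, for $\nu=0,1$ and $|u|\le2h$,
\[
\big\|Z^{(\nu)}(u)-2\Re\big(\vartheta F^{(\nu)}(u)\big)\big\|_2\ll\cL^{2\nu/3}.
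\]
\end{lemma}

\begin{proof}
Let $s_0=1/2+it$ and $g(z)=X^{-z}\gamma_\chi(s_0+z)/\gamma_\chi(s_0)$. Since $q^2\asymp X$, Stirling's formula and \eqref{LRS} show that $g$ is holomorphic for $-1/25\le\Re z\le1$, with $g$ and $g'$ bounded there uniformly in $\chi$. Also $g(0)=1$. We integrate $\Lambda(s_0+iu+z,\chi)e^{z^2}/z$ along $\Re z=\pm1$ and use \eqref{FE} on the left line. This gives $Z(u)=2\Re(\vartheta F_1(u))$, where $\vartheta=\eps_\chi^{-1/2}\gamma_\chi(s_0)/|\gamma_\chi(s_0)|$ and
\[
F_1(u)=\frac1{2\pi i}\int_{(1)}g(iu+z)\sum_na(n)\Big(\frac Xn\Big)^{iu+z}e^{z^2}\frac{dz}z.
\]

By \eqref{LS} and \eqref{rough}, the terms with $2^kX<n\le2^{k+1}X$ contribute $O((k+1)2^{-k/2})$ to the $L^2$ norms of $F_1$ and $F_1'$. For the terms with $n\le X$ we move to $\Re z=-1/25$. The new integral and its derivative have bounded norm, because
\[
\sum_{n\le X}\frac{|\lambda(n)|^2}n\Big(\frac nX\Big)^{2/25}\Big(1+\log\frac Xn\Big)^2\ll1.
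\]
The residue at $z=0$ is $g(iu)F_2(u)$, where $F_2(u)=\sum_{n\le X}a(n)(X/n)^{iu}$. We have $\|F_2^{(\nu)}(u)\|_2\ll\cL^{\nu+1/2}$. Hence $(g(iu)-1)F_2(u)$ has norm $\ll h\cL^{1/2}\ll1$, and its derivative has norm $\ll\cL^{1/2}(1+h\cL)\ll\cL^{2/3}$. Finally, $F_2-F$ is supported on $n\asymp X$, so it and its derivative have bounded norm.
\end{proof}

\section{Estimates for the Euler products}

For $\Re s\ge-1/50$ define
\[
E_j(s)=\sum_{p\mid m\Rightarrow p\le y_j}a(m)m^{-s}=\prod_{p\le y_j}\prod_{k=1}^4\Big(1-\frac{\alpha_k(p)\chi(p)}{p^{1/2+it+s}}\Big)^{-1}.
\]
The series converges absolutely by \eqref{LRS}. Taking the logarithm factor by factor, put
\[
G_j(z)=\log E_j(z/D_j)-\sum_{p\le y_j}a(p),\qquad Y_j=1+\sup_{|\Re z|\le1}\frac{|G_j(z)|}{(1+|\Im z|)^{1/8}},
\]
and $\Theta_j=\exp(2Y_j^{4/3})$. Young's inequality gives $Y_j(1+|v|)^{1/8}\le2Y_j^{4/3}+|v|^{1/2}/4$. Hence, for $|\Re z|\le1$ and $\Im z=v$,
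\begin{equation}\label{euler}
\Theta_j^{-1}e^{-|v|^{1/2}/4}\le e^{-S_j}|E_j(z/D_j)|\le\Theta_je^{|v|^{1/2}/4}.
\end{equation}

\begin{lemma}\label{Y}
For $0\le j\le J$ and integers $16\le m\le H/60$ we have $\|Y_j\|_{2m}\ll\sqrt m$.
\end{lemma}

\begin{proof}
Let $|\Re z|\le2$, and expand $G_j(z)$ as a sum over prime powers $p^k$. By \eqref{LRS} the terms with $k\ge60$ contribute $O(1)$. For each $k<60$ we may apply \eqref{moments}, since $y_j^{km}\le X$. If $2\le k<60$, the sum of the squared moduli of the coefficients is $\ll\sum_p\mu_p^4p^{-2}\ll1$. If $k=1$, it is
\[
\ll\sum_{p\le y_j}\frac{|\lambda(p)|^2}p\min\Big(1,\frac{|z|\log p}{D_j}\Big)^2\ll\log(2+|z|).
\]
Therefore $\E|G_j(z)|^{2m}\le(Cm\log(2+|z|))^m$.

By subharmonicity, the supremum of $|G_j|^{2m}$ on $|\Re z|\le1$, $|\Im z-n|\le1/2$ is at most its integral over $|\Re z|\le2$, $|\Im z-n|\le3/2$. It follows that
\[
\E(Y_j-1)^{2m}\le\sum_{n\in\mathbb Z}\frac{(C'm\log(2+|n|))^m}{(1+|n|)^{m/4}}\le(C''m)^m\sum_{n\in\mathbb Z}(1+|n|)^{-m/8}.
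\]
The last sum is bounded for $m\ge16$.
\end{proof}

\section{Splitting $F(u)$}

The functions $\phi_1(\xi)=\rho(\xi)-\rho(e\xi)$ and $\phi_2(\xi)=\rho(\xi)-\rho(\xi+1)$ are supported in $[0,2]$. For $\xi\le\cL$ we have the telescoping identity
\[
1-\rho(\xi/D_J)=\sum_{0\le j<J}\phi_1(\xi/D_j)+\sum_{1\le k\le H}\phi_2(\xi/D-k).
\]
Accordingly
\begin{equation}\label{split}
F(u)=\sum_{0\le j<J}P(u;\phi_1,j,X)+\sum_{1\le k\le H}y^{iku}P(u;\phi_2,0,Xy^{-k}),
\end{equation}
where
\[
P(u;\phi,j,x)=\sum_na(n)\Big(\frac xn\Big)^{iu}\phi\Big(\frac{\log(x/n)}{D_j}\Big).
\]
The next lemma takes the place of a mollified moment.

\begin{lemma}\label{piece}
Let $\phi\in\{\phi_1,\phi_2\}$, $0\le j\le J$ and $1\le x\le X$. There is a function $B$, independent of $u$, such that for all real $u$ and $\nu=0,1$,
\[
|P^{(\nu)}(u;\phi,j,x)|\le D_j^\nu\,e^{S_j}\,\Theta_j\,e^{|uD_j|^{1/2}}B.
\]
\end{lemma}

\begin{proof}
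Write $\xi^\nu e^\xi\phi(\xi)=\int\psi(v)e^{iv\xi}dv$, where $\psi$ satisfies \eqref{gevrey}. Factor $n=mr$, with $m$ composed of primes up to $y_j$ and $r$ being $y_j$-rough. As $\phi$ vanishes on the negative axis, we may impose $r\le x$ and leave $m$ unrestricted. With $s=(-1+iv)/D_j$ we obtain
\[
P^{(\nu)}(u;\phi,j,x)=(iD_j)^\nu\int\psi(v-uD_j)E_j(s)R(s)\,dv,
\]
where
\[
R(s)=\sum_{\substack{r\le x\\ r\ y_j\text{-rough}}}a(r)\Big(\frac xr\Big)^s.
\]
This sum has length at most $X$. By \eqref{LS}, \eqref{rough} and partial summation,
\[
\|R(s)\|_2^2\ll\sum_{\substack{r\le x\\ r\ y_j\text{-rough}}}\frac{|\lambda(r)|^2}r\Big(\frac rx\Big)^{2/D_j}\ll1+\frac1{D_j}\int_1^x\Big(\frac\xi x\Big)^{2/D_j}\frac{d\xi}\xi\ll1.
\]
We have $\psi(v-uD_j)\ll\exp(|uD_j|^{1/2}-|v|^{1/2})$. In view of \eqref{euler}, we can take for $B$ a constant multiple of $\int e^{-3|v|^{1/2}/4}|R(s)|\,dv$.
\end{proof}

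Let $B_j$ be the function which the lemma attaches to $P(u;\phi_1,j,X)$. Put
\begin{equation}\label{M}
M_\nu=\sum_{0\le j<J}e^{-\nu j}e^{S_j-S_0}\Theta_jB_j.
\end{equation}
Applying the lemma to each term of \eqref{split}, we get for all real $u$
\begin{equation}\label{crude}
F^{(\nu)}(u)\ll D^\nu e^{S_0}e^{|uD|^{1/2}}(M_\nu+H^2\Theta_0B).
\end{equation}

A smooth average is much smaller. Let $\Phi(u)=\rho(|u|/h)$. This is smooth, equals $1$ on $[-h,h]$, and vanishes outside $[-2h,2h]$.

\begin{lemma}\label{average}
For $\nu=0,1$ we have
\[
\frac1h\int F^{(\nu)}(u)\Phi(u)\,du\ll H^\eps D^\nu e^{S_0}(M_\nu+\Theta_0B).
\]
\end{lemma}

\begin{proof}
On the support of $\Phi$ we have $|uD|\le2\log H$, so $e^{|uD|^{1/2}}\ll H^{\eps/2}$. Lemma \ref{piece} then bounds the first sum in \eqref{split} directly. For the $k$-th term of the second sum, integration by parts gives
\[
\Big|\int(y^{iku}P)^{(\nu)}\Phi\,du\Big|\le\frac1{kD}\int|(P\Phi^{(\nu)})'|\,du\ll\frac hkH^{\eps/2}D^\nu e^{S_0}\Theta_0B,
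\]
because $1/h\le D$. Summing over $k\le H$ costs a factor $\log H$.
\end{proof}

\section{Selecting the first terms}

We now bound the mean of $|Z^{(\nu)}|$ from below. Define the multiplicative function $b$ by
\[
\sum_{k\ge0}b(p^k)z^k=\prod_{i=1}^4(1-\alpha_i(p)z)^{-1/2},
\]
so that $b*b=\lambda$. Put $c=|b|*|b|$. Then $c\ge|\lambda|$, $c\ge|b|$, $c(p)=|\lambda(p)|$ and $c(p^k)\le(k+1)^3\mu_p^k$. By \eqref{mu} and \eqref{mertens},
\begin{equation}\label{c}
\sum_{p\mid r\Rightarrow y<p\le X}\frac{c(r)^2}r\ll H.
\end{equation}
Let $K=100\log H$ and $\sigma=K/\cL$, and define
\[
A(u)=\sum_{\substack{r\le X^{1/20}\\ r\ y\text{-rough}}}\frac{b(r)\chi(r)}{r^{1/2+\sigma+it+iu}},\qquad I=\frac1h\int_{-h/2}^{h/2}|A(u)|^2du.
\]

\begin{proposition}\label{key}
Let $\nu\in\{0,1\}$. For every $\chi\in\cF$ such that $Z^{(\nu)}$ does not take both signs in $[-2h,2h]$, we have
\[
I\ll H^\eps\Theta_0\big(M_\nu+\Theta_0B+e^{-S_0}\cL^{-\nu/3}B\big).
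\]
\end{proposition}

\begin{proof}
By hypothesis $\int_{-h}^h|Z^{(\nu)}|\le|\int Z^{(\nu)}\Phi|$. Lemmas \ref{afe} and \ref{average} therefore give
\begin{equation}\label{L1}
\frac1h\int_{-h}^h\big|\Re\big(\vartheta F^{(\nu)}(u)\big)\big|\,du\ll H^\eps D^\nu e^{S_0}(M_\nu+\Theta_0B)+\cL^{2\nu/3}B.
\end{equation}
From the function on the left we shall extract by convolution the short sum
\[
U(u)=\sum_na(n)n^{-\sigma-iu}\rho\Big(\frac{20\log n}{\cL}\Big).
\]

Put
\[
f_\nu(x)=e^{-Kx}\rho(-Kx)\cdot(1-x)^{-\nu}\rho(20x)\rho(-x)=\int k_\nu(v)e^{-ivx}dv,
\]
where $f_\nu(x)=0$ for $x\ge1/10$. The second factor has Fourier transform satisfying \eqref{gevrey}. So does $e^{-x}\rho(-x)$, since the sum of this function and its derivative is $-e^{-x}\rho'(-x)$. The kernel $k_\nu$ is the convolution of these two transforms, one of them dilated by $K$. Hence
\begin{equation}\label{kernel}
\int|k_\nu(v)|\exp\big(\tfrac12|v/K|^{1/2}\big)dv\ll1.
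\end{equation}
We claim that
\begin{equation}\label{conv}
\vartheta(i\cL)^\nu X^{iu}U(u)=\int k_\nu(v)e^{-iv}\,2\Re\big(\vartheta F^{(\nu)}(u+v/\cL)\big)\,dv.
\end{equation}
Indeed, put $x_n=(\log n)/\cL\in[0,1]$. Taking $\nu$ derivatives multiplies the $n$-th term of $F$ by $(i\cL(1-x_n))^\nu$, and the integration multiplies it by $f_\nu(x_n)$. The weight in the definition of $F$ equals $1$ when $x_n\le1/10$. The $n$-th term of $\overline F$ is multiplied by $f_\nu(2-x_n)=0$. This proves \eqref{conv}.

Take absolute values in \eqref{conv} and average over $|u|\le h/2$. In the range $|v|\le h\cL/2$ we use \eqref{L1}. In the remaining range $|v|/K\ge H/200$, and we use \eqref{crude}. Since $|v/H|^{1/2}\le\frac14|v/K|^{1/2}$ for large $H$, the bound \eqref{kernel} saves there any fixed power of $H$. We conclude that
\begin{equation}\label{U}
\frac1h\int_{-h/2}^{h/2}|U(u)|\,du\ll H^\eps e^{S_0}(M_\nu+\Theta_0B)+\cL^{-\nu/3}B.
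\end{equation}

Next we remove the small primes from $U$. Let $R_1(u)$ be the sum of $a(r)r^{-iu}$ over the $y$-rough $r\le X$. By \eqref{LS} and \eqref{c} we have $\|R_1(u)\|_2\ll H^{1/2}$. Let $V(u)$ be the part of $U(u)$ supported on $y$-rough integers. Then
\begin{align*}
U(u)&=\int k_0(v)E_0\big(i(u+v/\cL)\big)R_1(u+v/\cL)\,dv,\\
V(u)&=\int k_0(v)R_1(u+v/\cL)\,dv.
\end{align*}
For $|u|\le h$, Cauchy's estimate and \eqref{euler} give
\[
E_0\big(i(u+v/\cL)\big)-E_0(iu)\ll\frac{|v|}H\,e^{S_0}\Theta_0\exp\big(\tfrac14(\log H)^{1/2}+\tfrac14|v/H|^{1/2}\big).
\]
Using \eqref{kernel} and $KH^{-1/2}\exp((\log H)^{1/2})\ll1$, we deduce
\[
|U(u)-E_0(iu)V(u)|\le e^{S_0}\Theta_0B.
\]

Finally, $V$ and $A^2$ are supported on $r\le X^{1/10}$, and their coefficients agree for $r\le X^{1/20}$. So \eqref{LS} and \eqref{c} give $\|V(u)-A(u)^2\|_2^2\ll e^{-K/10}H\ll1$. By \eqref{euler} we have $|E_0(iu)|\gg H^{-\eps}\Theta_0^{-1}e^{S_0}$ for $|u|\le h$. Therefore
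\[
|A(u)|^2\ll H^\eps\Theta_0\big(e^{-S_0}|U(u)|+\Theta_0B\big).
\]
Averaging over $u$ and inserting \eqref{U} proves the proposition, with $2\eps$ in place of $\eps$.
\end{proof}

\section{Computing the variance of $I$}

Put
\[
C(v)=\Re\sum_{y<p\le X}\frac{|\lambda(p)|^2}{p^{1+2\sigma+iv}},\qquad I_0=e^{C(0)/4},\qquad W=(I/I_0-1)^2.
\]
For $|v|\le h$, \eqref{mertens} gives
\[
C(v)=\int_D^\cL e^{-2\sigma\xi}\cos(v\xi)\frac{d\xi}\xi+O(D^{-2}).
\]
In particular $C(0)=\log(H/K)+O(1)$, so
\begin{equation}\label{I0}
I_0\asymp(H/\log H)^{1/4}.
\end{equation}
By the second mean value theorem, $C(v)\ll1/(|v|D)$ if $|v|D\ge1$, and $C(v)\le-\log(|v|D)+O(1)$ if $|v|D<1$. In both cases
\begin{equation}\label{cov}
e^{C(v)/2}\le1+O\big((|v|D)^{-1/2}\big).
\end{equation}

\begin{lemma}\label{variance}
We have $\Em W\ll(\log H)^{-1/2}$ and $\PP(I<I_0/2)\ll(\log H)^{-1/2}$.
\end{lemma}

\begin{proof}
Define $A^*(u)$ like $A(u)$, but with $r$ running over all integers composed of primes in $(y,X]$, and let $I^*$ be the corresponding mean square. Then $A^*$ is an Euler product, and $b(p)=\lambda(p)/2$. Computing one prime at a time and using \eqref{mu}, we find
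\begin{align*}
\Em|A^*(u)|^2&=I_0\big(1+O(y^{-1/10})\big),\\
\Em|A^*(u)A^*(u')|^2&=I_0^2\,e^{C(u-u')/2}\big(1+O(y^{-1/10})\big).
\end{align*}
We integrate over $u$ and $u'$ by means of \eqref{cov}. Since $hD=\log H$, this gives
\[
\Em(I^*-I_0)^2\ll I_0^2(\log H)^{-1/2}.
\]
The series $(A^*-A)^2$ is supported on $r>X^{1/10}$. By \eqref{c},
\[
\Em|A^*(u)-A(u)|^4\ll e^{-K/5}H=H^{-19},\qquad\Em|A^*(u)|^4\ll H.
\]
Hence $\Em(I-I^*)^2\ll1$, and the first assertion follows.

By Cauchy's inequality and \eqref{c}, we can write
\begin{equation}\label{Wpoly}
W=\sum_{m,n\le Q^{1/5}}W_{m,n}\chi(m)\bar\chi(n),\qquad\sum_{m,n}|W_{m,n}|\ll(X^{1/20}H)^2\ll Q^{1/4}.
\end{equation}
So $\E W=\Em W+O(Q^{-1/2})$ by \eqref{model}. The second assertion follows because $W\ge1/4$ when $I<I_0/2$.
\end{proof}

\section{Detecting the sign changes}

We now prove Theorem \ref{t4}. By \eqref{moments} and \eqref{mertens},
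\begin{equation}\label{walk}
\E|S_i-S_j|^4\ll|i-j|^2,\qquad\E S_0^2\ll\ell.
\end{equation}

\begin{proof}[Proof of \textup{(c)}]
Put $v=(\log H)^{1/2}$. We require that $I\ge I_0/2$, that $S_0\ge-\ell/3$, and that for all $j$
\[
Y_j\le(j+v)^{1/2},\qquad S_j-S_0\le(j+v)/2.
\]
By Lemma \ref{variance}, Lemma \ref{Y} with $m=16$, and \eqref{walk}, these conditions fail with probability
\[
\ll\frac1v+\frac1\ell+\sum_{j\ge0}\Big(\frac1{(j+v)^{16}}+\frac{j^2}{(j+v)^4}\Big)\ll\frac1v.
\]
When they hold we have $\Theta_j\ll e^{(j+v)/4}$, so \eqref{M} gives $M_1\ll e^v\sum_je^{-j/4}B_j=e^vB$. If in addition $Z'$ does not take both signs in $[-2h,2h]$, then $I_0\ll H^{2\eps}B$ by Proposition \ref{key}. For small $\eps$, \eqref{I0} shows that $B\gg H^{1/5}$. This has probability $O(H^{-2/5})$.
\end{proof}

\begin{proof}[Proof of \textup{(b)}]
Write $\log H=\omega\sqrt\ell$, where $\omega\to\infty$. Each difference $S_j-S_J$ is a sum of increments over dyadic blocks, with at most one block of each length. So \eqref{walk} gives
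\[
\big\|\max_j|S_j|\big\|_4\ll1+\sum_{2^k\le J}\Big(\frac J{2^k}\,4^k\Big)^{1/4}\ll\sqrt\ell.
\]
By this bound and Lemmas \ref{Y} and \ref{variance}, with probability $1-o(1)$ we have $I\ge I_0/2$ and, for all $j$,
\[
|S_j|\le\sqrt{\omega\ell},\qquad Y_j\le\ell^{1/4}.
\]
Then $e^{|S_j|}$, $\Theta_j$ and $J$ are all $H^{o(1)}$. If $Z$ does not take both signs in $[-2h,2h]$, Proposition \ref{key} again gives $I_0\ll H^{2\eps}B$, which has probability $o(1)$.
\end{proof}

For (a) we need a rare event. Put $x_j=S_{j-1}-S_j$ for $1\le j\le J$, so that $x_1+\dots+x_j=S_0-S_j$. Let $J_1=\lceil(\log\ell)^2\rceil$, and let $\cG(d)$ be the set of $\mathbf x\in\R^J$ such that
\[
x_1+\dots+x_j\ge\begin{cases}-d&\text{for }j\le J_1,\\ \log\ell-d&\text{for }J_1<j\le J.\end{cases}
\]

\begin{proof}[Proof of \textup{(a)}]
By Proposition A of the Appendix, there is a constant $d$ with
\begin{equation}\label{event}
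\PP\big(\mathbf x\in\cG(d),\ I\ge I_0/2\big)\gg\ell^{-1/2}(\log\ell)^{-1}.
\end{equation}
Apply Lemma \ref{Y} with $m=\lceil\log\ell\rceil$. Outside a set of probability $O(1/\ell)$, which we discard, we have $Y_j\ll\sqrt{\log\ell}$ and hence $\Theta_j\ll H^\eps$ for all $j$. On the rest of the event in \eqref{event} we have $e^{-S_0}\ll e^{-S_J}\ll1$ and
\[
M_0\ll H^\eps\Big(\sum_{j\le J_1}B_j+\frac1\ell\sum_{J_1<j<J}B_j\Big)\ll H^{2\eps}B.
\]
If $Z$ does not take both signs in $[-2h,2h]$, Proposition \ref{key} gives $I_0\ll H^{4\eps}B$, and so $B\gg H^{1/4-5\eps}$. Taking $\eps=\eta/100$, we see that this has probability
\[
\ll H^{-1/2+10\eps}\le\ell^{-1/2-\eta/4}.
\]
This is negligible compared with \eqref{event}, and Theorem \ref{t4} is proved.
\end{proof}

\appendix
\section{A random walk in the family}

\begin{propA}
Let $H=\ell^{1+\eta}$. There is a constant $d$ for which \eqref{event} holds.
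\end{propA}

\begin{proof}
We first treat the random model. There the $x_j$ are independent and symmetric. Consider either of the blocks $1\le j\le J_1$ and $J_1<j\le J$. Let $n$ be its length and $\Sigma$ the sum of its increments. Then $\Sigma$ is a sum over primes of independent symmetric terms bounded by $4$, and its variance is $\asymp n$ by \eqref{mertens}. By L\'evy's inequality, all partial sums within the block are at least $-d_0$ with probability at least
\[
1-2\Pm(\Sigma<-d_0)=\Pm(|\Sigma|\le d_0).
\]
By the Berry--Esseen theorem this is $\gg n^{-1/2}$ if $d_0$ is a large constant. The same theorem gives $\Pm(\Sigma\ge\log\ell)\gg1$ for the first block. The two events for the first block are increasing in the $x_j$, so they are positively correlated by Harris's inequality. As the blocks are independent,
\begin{equation}\label{ballot}
\Pm(\mathbf x\in\cG(d_0))\gg(J_1J)^{-1/2}\gg\ell^{-1/2}(\log\ell)^{-1}.
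\end{equation}

Next we smooth this event. Let $k(\xi)$ be the probability density proportional to $(\sin(\xi/100)/\xi)^{100}$. It has exponential type $1$, so $\int|k^{(n)}|\le1$ for all $n$ by Bernstein's inequality. Put $\tau_j=j^2\ell^{1/10}$, and let $\xi_1,\dots,\xi_J$ be independent with densities $\tau_jk(\tau_j\xi)$. For $\mathbf x\in\R^J$ let $w(\mathbf x)$ be the probability that $(x_j+\xi_j)_j$ lies in $\cG(d_0+1)$. The $L^{40}$ norm of $\sum|\xi_j|$ is $O(\ell^{-1/10})$, so this sum exceeds $1$ with probability $O(\ell^{-4})$. Hence
\begin{equation}\label{sandwich}
\mathbf 1_{\cG(d_0)}-O(\ell^{-4})\le w\le\mathbf 1_{\cG(d_0+2)}+O(\ell^{-4}).
\end{equation}
Moreover $w\ge0$ and $|\partial_1^{n_1}\cdots\partial_J^{n_J}w|\le\prod_j\tau_j^{n_j}$.

Put $m_j=2\lceil j^4\ell^{1/4}\rceil$. Let $w_0$ be the Taylor polynomial of $w$ at the origin, of degree less than $m_j$ in each $x_j$. If $\mathcal R_j$ denotes the operator of taking the Taylor remainder in $x_j$, then $w_0=\prod_j(1-\mathcal R_j)w$. Expanding the product and using the integral form of the remainders, we obtain
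\begin{equation}\label{taylor}
|w-w_0|\le w_1,\qquad w_1=\prod_{j=1}^J\Big(1+\frac{(\tau_jx_j)^{m_j}}{m_j!}\Big)-1.
\end{equation}
Hoeffding's inequality and \eqref{mertens} give $\Em x_j^{m}\le(Cm)^{m/2}$ for even $m$. Since $\tau_j/\sqrt{m_j}\le\ell^{-1/40}$, we get
\[
\Em\frac{(\tau_jx_j)^{m_j}}{m_j!}\le\Big(\frac{C'\tau_j}{\sqrt{m_j}}\Big)^{m_j}\le e^{-m_j},
\]
and by independence $\Em w_1\ll\ell^{-4}$.

Now regard $w_0$ and $w_1$ as linear combinations of terms $\chi(m)\bar\chi(n)$. The integers $m,n$ which occur, and the sum of the moduli of the coefficients, are at most
\[
\prod_{j=1}^J(1+4\tau_jy_{j-1})^{m_j}=\exp\big(O(\ell^{7}+\ell^{1/4}\cL/H)\big)=Q^{o(1)}.
\]
Let $f$ be either $1$ or $W$. By \eqref{Wpoly} and \eqref{model} we have $\E(w_if)=\Em(w_if)+O(Q^{-1/3})$ for $i=0,1$. The function $f$ is non-negative, it satisfies $\Em f\ll1$, and it involves only primes greater than $y$, so it is independent of $\mathbf x$ in the model. Using \eqref{taylor} both in the family and in the model, we find
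\[
\E(wf)=\Em w\cdot\Em f+O(\ell^{-4}).
\]

The indicator function of $I\ge I_0/2$ is at least $1-4W$. With \eqref{sandwich} this yields
\[
\PP\big(\mathbf x\in\cG(d_0+2),\ I\ge I_0/2\big)\ge\Em w\cdot(1-4\Em W)-O(\ell^{-4}).
\]
Here $\Em W\to0$ by Lemma \ref{variance}, and $\Em w\gg\ell^{-1/2}(\log\ell)^{-1}$ by \eqref{ballot} and \eqref{sandwich}. The proposition follows with $d=d_0+2$.
\end{proof}

\end{document}
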